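\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Ent{\mathrm{Ent}}
\def\eps{\varepsilon}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}

\title{The sharp threshold for clique packings with a linear leave in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The leave of a $K_q$-packing in a graph is the set of edges that the packing does not cover. Yuster asked how large $p$ must be for $G(n,p)$ to have a $K_q$-packing whose leave has at most $qn$ edges. We find the sharp threshold for every $q\ge3$: it is the point where an edge lies in $\frac{q-1}{q+1}\log n$ copies of $K_q$ on average. This is done by completing a random greedy packing with the help of an entropy argument.
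\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a graph and let $q\ge3$ be fixed. A \emph{$K_q$-packing} is a set of edge-disjoint copies of $K_q$ in $G$, and its \emph{leave} is the set of uncovered edges. We write $\ell_q(G)$ for the smallest size of a leave. Thus the triangle packing number is $\nu(G)=(e(G)-\ell_3(G))/3$. Let $G(n,p)$ be the binomial random graph. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$.

In this paper we study $\ell_q(G(n,p))$. There are two simple reasons for it to be large. First, the degree of a vertex in the leave is congruent modulo $q-1$ to its degree in $G$. These residues are nearly equidistributed, so the leave has at least $(\frac{q-2}{4}-o(1))n$ edges. Second, the leave contains every edge that lies in no copy of $K_q$. An edge lies on average in
\[
d:=\binom{n-2}{q-2}p^{\binom q2-1}
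\]
copies, and for $d=O(\log n)$ it lies in none with probability about $e^{-d}$.

The nibble method gives a leave of $o(n^2p)$ edges when $d$ is large (see Frankl and R\"odl~\cite{FR}). Bennett, Dudek and Zerbib~\cite{BDZ} analyzed an online greedy process for triangles with $p$ near $n^{-1/2}$. They were motivated by Tuza's conjecture for random graphs, which was then proved in~\cite{BCD,KP}. Such methods stop far short of a linear leave. For instance, random triangle removal from $K_n$ leaves $(\frac1{2\sqrt2}+o(1))n^{3/2}$ edges~\cite{OA,K2}. In 2007 Yuster posed the following problem.

\begin{problem}[Yuster~\cite{Y}]\label{prob}
Find the threshold for $G(n,p)$ to satisfy $\ell_q(G(n,p))\le qn$.
\end{problem}

For $q=3$ he conjectured that $p\ge(1+\eps)\sqrt{(\log n)/n}$ is enough. Keevash~\cite{K1} showed that w.h.p.\ $\ell_3(G(n,1/2))=(\frac14+o(1))n$. The best published bound that we know of is the following.

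\begin{theorem}[Delcourt, Kelly and Postle~\cite{DKP}]\label{thm:dkp}
Let $\eps>0$. If $q=3$ and $p\ge n^{-1/3+\eps}$, or if $q\ge4$ and $p\ge n^{-1/(q+1/2)+\eps}$, then w.h.p.\ $\ell_q(G(n,p))\le(q-2)n+O(1)$.
\end{theorem}

We are interested in much smaller $p$, since $d$ has order $\log n$ already when $p=n^{-2/(q+1)+o(1)}$. Our main result says that from there on the two obstructions above are essentially the only ones.

\begin{theorem}\label{thm:main}
Fix $q\ge3$ and $a,\eps>0$. If $d\ge a\log n$ and $p\le n^{-\eps}$, then w.h.p.
\[
\ell_q(G(n,p))\le\Big(\frac{q-2}{4}+o(1)\Big)n+n^{\frac{2q}{q+1}-a+\eps}.
\]
\end{theorem}

The proof is given in Section~\ref{sec:main}. As an application we solve Problem~\ref{prob} for every $q$. Let
\[
p_q:=\left(\frac{(q-1)!\,\log n}{(q+1)\,n^{q-2}}\right)^{1/(\binom q2-1)} .
\]

\begin{theorem}\label{thm:sharp}
Fix $q\ge3$ and $\eps>0$, and let $G=G(n,p)$.
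\begin{enumerate}[(i)]
\item If $p\ge(1+\eps)p_q$, then w.h.p.\ $\ell_q(G)\le qn$. If also $p\le n^{-\eps}$, then w.h.p.\ $\ell_q(G)=(\frac{q-2}4+o(1))n$.
\item If $1/n\ll p\le(1-\eps)p_q$, then w.h.p.\ $\ell_q(G)\gg n$.
\item If $d=(a+o(1))\log n$ with $0<a<\frac{q-1}{q+1}$, then w.h.p.\ $\ell_q(G)=n^{\frac{2q}{q+1}-a+o(1)}$.
\end{enumerate}
\end{theorem}

So the leave becomes linear before every edge lies in a copy of $K_q$, which requires $d\ge(\frac{2q}{q+1}-o(1))\log n$. Theorem~\ref{thm:sharp} is deduced in Section~\ref{sec:sharp}.

Several ingredients of the proof are borrowed. We analyze the greedy process by Spencer's branching argument~\cite{S}, as in~\cite{KP}. The couplings in Section~\ref{sub:spr} adapt those of Riordan~\cite{R} and McDiarmid~\cite{McD}. We replace edges by graphs with the same divisibility properties, as is done with the ``fake edges'' of~\cite{DP,DKP}. The principle that nearly maximal entropy forces nearly uniform marginals is central in the work of Johansson, Kahn and Vu~\cite{JKV}. Paying for a conditioning by a small number of errors goes back to Marton~\cite{M}. The main new steps are Lemma~\ref{lem:abs} and its use in Sections~\ref{sub:cond} and~\ref{sub:run}.

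\section{Finding a clique packing through a random process}\label{sec:main}

\subsection{Outline of the algorithm}

We first remove copies of $K_q$ from $G=G(n,p)$ greedily at random. This leaves a graph $L$ of maximum degree $o(np)$. We do not look at the removed copies, so they remain available as a source of randomness. With some of them we cut $L$ into pieces of bounded size.

The pieces are then handed to absorbers. An absorber here is a large union $H$ of random copies of $K_q$. An entropy argument shows that $H$ remains decomposable when a suitable small graph is added to it in a random position, and that this can be repeated many times.

Our pieces are not in random positions. We therefore rewrite each of them as a sum of copies of $K_q$, one graph on random vertices, and several graphs that contain just one prescribed vertex each. An absorber may still fail at $o(n)$ vertices. By symmetry, with probability $e^{-o(n)}$ these avoid all the vertices that we need. We condition on this event, at the price of $o(n)$ uncovered edges. To make the conditioning legitimate we mix the real graphs with dummy ones, so that the input of each of these absorbers has exactly the conditioned distribution.

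At several points we add \emph{virtual} edges, which need not belong to $G$. At the end we delete the copies of $K_q$ that use them. Each virtual edge thus contributes $O(1)$ edges to the leave.

\subsection{Preliminaries}

We identify graphs with their edge sets, and $+$ denotes the sum of multigraphs. A \emph{clique} is a copy of $K_q$. Put
\[
Q=\tbinom q2,\quad m=\tfrac{q+1}2,\quad \lambda=\log n,\quad D=np,\quad N=n^2p,\quad \pi=pn^{2-q}.
\]
A graph is \emph{decomposable} if it is an edge-disjoint union of cliques. It is \emph{divisible} if $Q$ divides its size and $q-1$ divides all its degrees. We use two known results.

\begin{theorem}[\cite{BKLO} and \cite{DP}; see also \cite{DKP}]\label{thm:known}
Let $X$ be a divisible graph.
\begin{enumerate}[(i)]
\item There is a graph $A$, in which $V(X)$ is independent, such that $A$ and $A+X$ are decomposable.
\item There is $C=C(q)$ such that the following holds. If $X\subseteq K_n$ and $\Delta(X)\le n/C$, then there is $A\subseteq K_n-X$ with $\Delta(A)\le C\max\{\Delta(X),\sqrt n\log n\}$ such that $A$ and $A+X$ are decomposable.
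\end{enumerate}
\end{theorem}

We also use Janson's inequality \cite[Theorem 2.14]{JLR}. Let $X$ count the members of a family of sets that are contained in a binomial random set, and suppose that the expected number of intersecting pairs of such members is $o(1)$. If $\E X\to\infty$, then for fixed $0<x<1$ we have $\P(X\le x\E X)\le\exp\{-(1-x+x\log x-o(1))\E X\}$.

Split $G$ at random into classes $G^0,G^1,\dots,G^k$. A pair belongs to $G^0$ with probability $\lambda^2/n$, and to each other class with probability $p_0=(p-\lambda^2/n)/k$. Define $d_0,D_0,\pi_0$ by using $p_0$ in place of $p$. Choose $k$ as large as possible subject to $d_0\ge10\lambda$, and let $k=1$ if this is impossible. Then $d_0=\Theta(\lambda)$, and
\begin{equation}\label{eq:bal}
n^{q-z}p_0^{Q-\binom z2}=n^{-(q-z)(z-2)/(q+1)+o(1)}=n^{-\Omega(1)}\qquad\text{for }3\le z<q.
\end{equation}

For a graph $B$, let $B^\circ$ be obtained by replacing each edge $xy$ with a copy of $K_q-xy$ that has $q-2$ new vertices. If $B$ is divisible, then so is $B^\circ$.

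Let $K$ be a clique. An \emph{ear} on an edge $f$ of $K$ is a clique that meets $V(K)$ exactly in $f$. A \emph{sun} with center $K$ consists of one ear on each edge of $K$, the ears being disjoint outside $V(K)$. The union of the ears is $K+K^\circ$. A sun has $w=q+(q-2)Q$ vertices, and the first vertex of its center is its \emph{root}. A \emph{bridge over $xy$} is defined in the same way, except that $xy\in K$ has no ear. Its \emph{spine} is $K-xy$. Adding a bridge to the edge $xy$ and removing the clique $K$ replaces $xy$ by $(xy)^{\circ\circ}$. Suns and bridges have labelled vertices.

A random family $\cP$ of cliques is \emph{bounded} if
\[
\P(\cP=\cS\cup\{t\})\le O(\pi_0)\,\P(\cP=\cS)\qquad\text{whenever }t\notin\cS .
\]
Then any $j$ given cliques lie in $\cP$ with probability $O(\pi_0)^j$. Boundedness is preserved when we reweight by a decreasing function. If we condition on the presence of some cliques, then the others still form a bounded family.

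\begin{lemma}\label{lem:tame}
Let $H$ be $G(n,p_0)$ or the union of a bounded family $\cP$. With probability $1-O(n^{-10})$:
\begin{enumerate}[(i)]
\item a set $Z$ with $2\le|Z|<q$ lies in $O(\lambda)$ cliques whose edges not inside $Z$ all belong to $H$, and in $O(1)$ such cliques if $|Z|\ge3$;
\item each pair $xy$ lies in $O(1)$ members of $\cP$, and each further vertex lies in $O(1)$ bridges over $xy$ with ears in $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
A given graph $F$ of bounded size lies in $H$ with probability $O(p_0^{e(F)})$. If a set with $|Z|\ge3$ lies in many of the cliques in (i), then $j$ of them form a sunflower, where $j$ is a large constant. By \eqref{eq:bal}, such a sunflower appears anywhere with probability $n^{q-\Omega(j)}$. The same argument gives (ii). Given these bounds, any $C\lambda$ of the cliques through a pair include $j=\Omega(C\lambda)$ that are certified by disjoint sets of edges, or of members of $\cP$. This has probability at most $O(\lambda)^j/j!$.
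\end{proof}

We call a graph or family with these properties \emph{tame}.

We will look at bounded families only through \emph{requests}. Let $J=c_1\lambda$, where $c_1>0$ is a small constant. A request names a pair $xy$ and a set of \emph{wanted} bridges over it. A bridge is \emph{fresh} if its ears lie in $\cP$ and none of them appeared in an earlier answer. If there are $f$ fresh wanted bridges, then each is returned with probability $1/\max\{J,f\}$. With the remaining probability the answer is empty. We will keep the multigraph $R$ of requested pairs such that
\begin{equation}\label{eq:req}
\begin{gathered}
\Delta(R)=o(D_0),\quad\text{all multiplicities are }o(\lambda),\\
\text{and any }qQ\lambda\text{ vertices span }o(\lambda^2)\text{ edges of }R .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:req}
Suppose that $\cP$ is bounded conditionally on all other sources of randomness, and that requests satisfying \eqref{eq:req} are chosen adaptively.
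\begin{enumerate}[(i)]
\item Given the past, any specified bridge is returned with probability $O(n^{-(q-2)Q})$. In other words, its new vertices have bounded density with respect to the uniform distribution.
\item With probability $1-O(n^{-10})$, for every pair fewer than $J$ of the bridges over it ever cease to be fresh.
\end{enumerate}
\end{lemma}

\begin{proof}
The likelihood of a sequence of answers is the indicator that the returned ears are present, times a decreasing function of $\cP$. So the unseen cliques stay bounded. Since $\pi_0^{Q-1}/J=O(n^{-(q-2)Q})$, we get (i).

For (ii), tameness shows that it is enough to exclude $j=\Theta(\lambda)$ bridges over a pair $xy$ that share only $x$ and $y$ and all cease to be fresh. We may take $j\le J$. The expected number of such systems of bridges in $\cP$ is $e^{O(\lambda)}$. Fix one, and condition on the presence of its set $\cS$ of ears. The probability that an answer contains an ear from $\cS$ is at most $1/J$ times the expected number of fresh bridges over the requested pair that use such an ear. We sum these expected numbers over all requests. After summing over its new vertices, each ear outside $\cS$ contributes a factor $O(p_0)$.

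Consider first bridges with exactly one ear in $\cS$. There are $O(\lambda)$ choices for the spine edge in this ear. Since $\Delta(R)=o(np_0)$, each choice contributes $o(n^{q-2}p_0^{Q-1})=o(\lambda)$. Bridges with at least two ears in $\cS$, but not all, contribute $n^{-\Omega(1)}$ by \eqref{eq:bal}. Finally, consider bridges with all ears in $\cS$. There are $O(\lambda)$ of these over $xy$, and $O(1)$ over any other pair of vertices of $\cS$. By \eqref{eq:req} they contribute $o(\lambda^2)$.

Hence the conditional probabilities sum to $o(\lambda)$. So the probability that at least $j/Q$ answers meet $\cS$ is $e^{-\omega(\lambda)}$, which beats the union bound.
\end{proof}

\subsection{Tracking the removal process}\label{sub:rem}

For each $i\ge1$, give every clique an independent uniform time in $[0,d_0]$. When its time comes, remove the clique from $G^i$ if all its edges are still there. Let $G(\sigma)$ be what remains of $G$ at time $\sigma$. For constants $0<\delta<s$, let $\cT$ be the set of cliques removed by time $\delta$. Let $\cP^i$ be the set of cliques removed from $G^i$ during $(\delta,s]$.

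\begin{lemma}\label{lem:rem}
For each $\eta>0$ there are $\delta$ and $s$ such that, for each $i\ge 1$, with probability $1-O(n^{-3})$:
\begin{enumerate}[(i)]
\item $\Delta(G^i\cap G(s))\le\eta D_0$;
\item for every pair $xy$, all but $\eta\lambda$ of the copies of $K_q-xy$ in $G^i$ are spines of bridges with ears in $\cP^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ consist of $j=O(\lambda)$ \emph{parts}, which are either the edges of a star or copies of $K_q-xy$ that share only $x$ and $y$. Condition on $S\subseteq G^i$.

Whether an edge survives to time $\sigma$ is determined by the cliques through it with earlier times and, recursively, by whether their other edges survive to those times. Explore this recursion from each edge of $S$ in turn, starting at time $s$. Test only cliques whose other $q-2$ vertices have not been seen, and give up on the edge after a large constant number of positive tests.

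Earlier tests tell us that $O(\lambda)$ edges are present and that some decreasing events hold. By Harris's inequality and \eqref{eq:bal}, each test is positive with conditional probability $(1+o(1))p_0^{Q-1}$. So each exploration, given the earlier ones, converges to the branching process of~\cite{S}. That process is almost surely finite. In it an edge survives to time $\sigma$ with probability $y(\sigma)$, where $y'=-y^Q$ and $y(0)=1$. Thus
\[
y(\sigma)=(1+(Q-1)\sigma)^{-1/(Q-1)} .
\]

A clique that we overlooked contains an explored edge and a third seen vertex. Fix $A>0$. Given the explorations, the sunflower argument of Lemma~\ref{lem:tame} shows that with probability $1-n^{-A}$ there are $O(1)$ such cliques. The only exceptions are the parts of $S$ completed by the edge $xy$, and these have time at most $s$ independently with probability $o(1)$.

Call a part \emph{bad} unless each of its edges is removed during $(\delta,s]$ by a tested clique. A copy of $K_q-xy$ that is not bad is the spine of a bridge. For any $\eta'>0$, taking $\delta$ small and $s$ large gives
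\[
\P(\text{all }j\text{ parts are bad})\le(\eta')^{j-O(1)}+n^{-A}.
\]
For (i), apply Markov's inequality to the number of surviving stars with $j=\lfloor\lambda\rfloor$ edges. If (ii) fails and $G^i$ is tame, then the failure is witnessed by $j=\Omega(\eta\lambda)$ copies that share only $x$ and $y$. In both cases the displayed bound is multiplied by at most $O(1/\eta)^j$, so it suffices to take $\eta'$ small and $A$ large.
\end{proof}

Call a pair \emph{poor} if for some $i\ge 1$ it has fewer than $2\eta\lambda$ copies of $K_q-xy$ over it in $G^i$. By Janson's inequality we can fix $\eta$ so small that
\begin{equation}\label{eq:poor}
\P(xy\text{ is poor})\le n^{-a+\eps/2}\ \text{ if }k=1,\qquad\P(xy\text{ is poor})\le n^{-8}\ \text{ if }k>1 .
\end{equation}
Fix the corresponding $\delta$ and $s$, and take $c_1\le\eta/2$. Then w.h.p.\ every pair that is not poor has at least $2J$ bridges in each $\cP^i$.

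Part (i) holds for every $\eta$, so we can continue the process beyond time $s$ to obtain a packing of $G(s)$ whose leave $L\supseteq G^0$ w.h.p.\ satisfies $\Delta(L)\le\zeta^2D$, where $\zeta\to0$. We may assume that $\zeta\ge1/\log\lambda$. Put
\[
\beta=\zeta^{1/4},\qquad M=\lceil\beta N\rceil .
\]

Next take an outcome of $G$ and the process up to time $s$, and a clique $t$ that is edge-disjoint from $G$. Add $t$ to $G^i$, and let it be removed at time $\sigma\le s$. This gives another outcome in which everything else is unchanged. The probability density is multiplied by
\begin{equation}\label{eq:ratio}
\Big(\frac{p_0}{1-p}\Big)^Q\cdot\frac{1}{d_0}\cdot e^{-Y},\qquad 0\le Y\le\frac{2\sigma X}{d_0},
\end{equation}
where $X$ counts the cliques of $G^i+t$ that use an edge of $t$. This factor is always $O(\pi_0)$, and it is $\Omega(\pi_0)$ if $G^i$ is tame. In particular, each $\cP^i$ is bounded given $G(s)$, $L$, $\cT$ and the other families $\cP^j$.

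\subsection{Sprinkling}\label{sub:spr}

We now replace $\cT$ by an independent family. Let $\cQ$ contain each clique of $K_n$ independently with probability $c\pi$, independently of $G$. Here $c>0$ is a small constant.

\begin{lemma}\label{lem:spr}
Let $\mathcal W$ be a collection of packings in $K_n-G(\delta)$ that is determined by $G(\delta)$. If w.h.p.\ $\cQ$ contains a member of $\mathcal W$, then w.h.p.\ so does $\cT$.
\end{lemma}

\begin{proof}
Condition on $G(\delta)$, and consider only cliques that avoid it. Let $C$ be a large constant, and let $\cQ^+$ be binomial with probability $C^Qc\pi$. Since $p\le n^{-\eps}$, w.h.p.\ every pair lies in fewer than $C$ of its members. Each such pair nominates at most one of these members, each with probability $1/C$. Other pairs nominate nothing. Let $\cQ'$ be the packing formed by the cliques that are nominated by all their edges.

Suppose that one pair instead nominates its cliques independently with probability $1/C$. A member of $\mathcal W$ uses at most one of these cliques, so by the union bound this cannot increase the probability of containing a member. Making this change at every pair produces $\cQ$. Hence w.h.p.\ $\cQ'$ contains a member of $\mathcal W$. Moreover, deleting a clique $t\in\cQ'$ from $\cQ^+$ together with its nominations shows that $\P(\cQ'=\cS\cup\{t\})\le2C^Qc\pi\,\P(\cQ'=\cS)$.

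It remains to couple $\cQ'$ inside $\cT$. Go through the cliques $t$ in order. Let $\alpha$ and $\alpha'$ be the probabilities that $t\in\cQ'$ and that $t\in\cT$, given the earlier decisions. If $t\in\cT$, accept it with probability $\alpha/\alpha'$, and record only whether it was accepted. This works as long as $\alpha\le\alpha'$. We have $\alpha\le2C^Qc\pi$, and $\alpha=0$ if $t$ shares an edge with an accepted clique.

Otherwise we bound $\alpha'$ from below. The rejections reweight $\cT$ by a decreasing function that does not depend on whether $t\in\cT$. So by \eqref{eq:ratio}, $t$ shares an edge with $G$ with conditional probability $O(p)$. By Doob's inequality, w.h.p.\ the conditional probability that all classes are tame never drops below $3/4$. The lower bound in \eqref{eq:ratio}, summed over the $k$ classes, now gives $\alpha'=\Omega(\pi)$. It suffices to take $c$ small.
\end{proof}

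From now on we split $\cQ$ into independent binomial subfamilies as needed. There will be $O(1)$ of density $\Theta(\pi)$ and $O(k)$ of density $\Theta(\pi_0)$.

\begin{lemma}\label{lem:stream}
A binomial family of density $\Theta(\pi)$ can be coupled so that w.h.p.\ it contains the ears of $\lceil\sqrt{MN}\rceil$ independent uniformly random suns.
\end{lemma}

\begin{proof}
Split the family into $k$ families of density $\pi'=\Theta(\pi_0)$. In each of them it is enough to find a binomial set of suns of density $\alpha=o(n^{1-w}D_0)$. Go through the suns as in the previous proof, accepting a present sun with probability $\alpha/\alpha'$.

We show by induction that $\alpha'\ge(\pi')^Q/2$. If this has held so far, then all acceptance probabilities have been $o(1/\lambda)$, because $n^w(\pi')^Q=\Theta(nD_0\lambda)$. Adding the ears of the current sun to a tame family creates $O(\lambda)$ suns. So it multiplies the likelihood of the earlier decisions by $1-o(1)$. As before, w.h.p.\ the conditional probability of tameness stays above $3/4$, and the bound follows.
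\end{proof}

\subsection{Tracking the entropy}

Call a graph \emph{sparse} if $f(S):=m|S|-e(S)\ge q$ for every set $S$ of at least two vertices. An edge and a clique both have $f=q$. Gluing a new clique along an edge of a sparse graph keeps it sparse.

\begin{lemma}\label{lem:moves}
For every graph $X$, the graph $X^\circ$ is sparse. If $B$ is sparse and divisible, then $B$ can be transformed into the empty graph by adding and deleting cliques one at a time. All graphs on the way can be taken to be sparse and to have no edges inside $V(B)$ other than those of $B$.
\end{lemma}

\begin{proof}
We show more generally that $X^\circ+K$ is sparse for any clique $K$ on $V(X)$. Adding $j$ new vertices of one copy of $K_q-xy$ to a set adds at most $mj$ edges. So if $S$ has at least two vertices in $V(X)$, then $f(S)\ge f(S\cap V(X))\ge q$. Otherwise $S$ spans a subgraph of cliques that are disjoint apart from at most one common vertex, and again $f(S)\ge q$.

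It follows that we can pass from $X^\circ$ to $(X+K)^\circ$, and back, through sparse graphs. Indeed, we add an ear on each edge of $K$ and then delete $K$.

Now pass from $B$ to $B^{\circ\circ}$ by adding a bridge over each edge and deleting its center. Let $X=B^\circ$, and take $A$ from Theorem~\ref{thm:known}(i). Use a decomposition of $A$ to pass from $X^\circ$ to $(X+A)^\circ$. Then use a decomposition of $X+A$ to reach the empty graph.
\end{proof}

The next lemma provides the absorbers. Let $\gamma>0$ be a constant. Let $\Gamma$ be a graph on $[n]$ in which any $j$ vertices have $(1+o(1))\gamma^jn$ common neighbors, for all $j$ up to a large constant. Let $\mathcal B$ be a fixed finite set of sparse divisible graphs, and let $b=b(\mathcal B)$ be a large constant.

An \emph{absorber} is a random process that starts from the empty graph $H$ and makes $M$ steps. In each step it first adds $b$ cliques of $\Gamma$, one at a time. Given the past, each of them is uniform on a set containing all but $o(n^q)$ of the cliques of $\Gamma$. Then it may add one labelled copy in $\Gamma$ of some $B\in\mathcal B$, each copy having conditional probability $O(\beta n^{-v(B)})$. We require that $H$ is always simple and decomposable. A copy of $B$ in $\Gamma$ is \emph{rejected} at a step if adding it after the $b$ cliques would violate this requirement.

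\begin{lemma}\label{lem:abs}
For each $B\in\mathcal B$, the expected number of rejected copies of $B$, averaged over the $M$ steps, is $o(n^{v(B)})$. This holds uniformly over all absorbers with the same implicit bounds.
\end{lemma}

\begin{proof}
Let $T$ be the number of cliques in $\Gamma$. Put $u_*=QbM/e(\Gamma)$, and at step $j$ put $u=u_j=Qb(j+\sqrt\beta M)/e(\Gamma)$. Note that $nu^m\to\infty$. During step $j$, for every graph $F$ of bounded size,
\begin{equation}\label{eq:spread}
\P(F\subseteq H)\le(1+o(1))u^{e(F)} .
\end{equation}
To see this, partition $F$ according to the additions that supply its edges. A part with one edge contributes a factor of at most $(1+o(1))u$. A part with $v'\ge3$ vertices and $e'$ edges is sparse, so it contributes $O(un^{2-v'})=o(u^{e'})$.

\emph{Adding one clique.} Let $\mu_i$ be the law of $H$ after the first $i$ cliques of step $j$. If $H$ is this graph and $t$ is the next clique, let
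\[
X_{j,i}=\log\frac{\mu_{i+1}(H+t)}{u^Q\mu_i(H)} .
\]
By \eqref{eq:spread},
\begin{equation}\label{eq:exp}
\sum_{H,t}\mu_{i+1}(H+t)\le(1+o(1))Tu^Q,\qquad\text{and so}\qquad\E e^{X_{j,i}}\le1+o(1).
\end{equation}
Also $\E X_{j,i}=Q\log(1/u)-(\Ent(\mu_{i+1})-\Ent(\mu_i))$, where $\Ent$ denotes Shannon entropy.

Suppose that a copy of $B$ is added at the end of step $j$ with probability $\alpha_B=O(\beta)$. Given $H$, this addition has entropy at least $\sum_B\alpha_Bv(B)\log n$. Given the resulting graph, it has entropy at most $\sum_B\alpha_B\log(n^{v(B)}u_*^{e(B)})+o(1)$, by \eqref{eq:spread} and Jensen's inequality. So it raises $\Ent(H)$ by at least $\sum_B\alpha_Be(B)\log(1/u_*)-o(1)$.

On the other hand, subadditivity over the edges of $\Gamma$ shows that the final graph has entropy at most $\E e(H)\,(\log(1/u_*)+1)$. Therefore all the clique additions together raise the entropy by at most
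\[
QbM\big(\log(1/u_*)+1\big)+o(M)=Qb\sum_{j}\log(1/u_j)+o(M).
\]
This says that $\sum_{j,i}\E X_{j,i}\ge-o(M)$. Together with \eqref{eq:exp} it gives
\[
\sum_{j,i}\E\big[e^{X_{j,i}}-1-X_{j,i}\big]=o(M).
\]
The summands are nonnegative. So for all but $o(M)$ steps $j$, every $X_{j,i}$ tends to $0$ in probability.

Fix such a step. Call a pair $(H,t)$, where $t$ is a clique of $\Gamma$, \emph{$i$-regular} if $\mu_{i+1}(H+t)=(1+o(1))u^Q\mu_i(H)$, with a suitably slow $o(1)$. The regular pairs contribute $(1-o(1))Tu^Q$ to the sum in \eqref{eq:exp}. Hence, summing over the pairs that are not $i$-regular,
\begin{equation}\label{eq:irr}
\sum\mu_i(H)=o(n^q)\qquad\text{and}\qquad\sum\mu_{i+1}(H+t)=o(n^qu^Q).
\end{equation}

\emph{Adding $B$.} Let $B^*$ be the union of the graphs in the sequence given by Lemma~\ref{lem:moves}, and let $v=v(B^*)$. We take $b\ge e(B^*)$. Let $\phi$ be a uniformly random embedding of $B^*$ in $\Gamma$, and let $H\sim\mu_0$ be independent of $\phi$. Call a graph $F$ in the sequence, with $e=Qi$ edges, \emph{neutral} if w.h.p.
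\[
\mu_i(H+\phi F)=(1+o(1))u^{e}\mu_0(H).
\]
The empty graph is neutral. We claim that if one of two consecutive graphs $F$ and $F+K$ is neutral, then so is the other. It is enough to show that w.h.p.\ $(H+\phi F,\phi K)$ is $i$-regular.

Let $Y(H',t)$ count the injections $\phi$ with $\phi K=t$ and $\phi F\subseteq H'$, divided by $n^{v-q}u^e$. Since $F+K$ is sparse, $V(K)$ together with any $z$ further vertices spans at most $mz$ edges of $F$. So if two injections with the same $t$ have $z$ further image vertices in common, then their images of $F$ share at most $mz$ edges. By \eqref{eq:spread} and $nu^m\ge1$,
\begin{equation}\label{eq:sec}
\sum_{H',t}\mu_i(H')Y^2=O(n^q)\qquad\text{and}\qquad\sum_{H',t}\mu_{i+1}(H'+t)Y^2=O(n^qu^Q).
\end{equation}
If $F$ is neutral, then the probability of an irregular pair is at most
\[
o(1)+O(n^{-q})\sum\mu_i(H')Y(H',t),
\]
where the sum is over irregular pairs. If $F+K$ is neutral, then it is at most
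\[
o(1)+O(n^{-q}u^{-Q})\sum\mu_{i+1}(H'+t)Y(H',t).
\]
Both bounds are $o(1)$ by \eqref{eq:irr}, \eqref{eq:sec} and the Cauchy--Schwarz inequality. This proves the claim.

Thus $B$ is neutral. In particular, w.h.p.\ $H+\phi B$ is a possible state of the absorber, and so it is simple and decomposable. W.h.p.\ this remains true after the $b$ cliques of the step are added. Finally, $B^*$ induces $B$ on $V(B)$. So each copy of $B$ in $\Gamma$ equals $\phi B$ with probability $\Omega(n^{-v(B)})$, and the lemma follows.
\end{proof}

\subsection{Conditioning the absorbers}\label{sub:cond}

Let $g$ and $r$ be large constants that depend only on $q$, and let $\gamma=1/(8(g+1)(r+1))$. Split $[n]$ into $g$ nearly equal parts $V_1,\dots,V_g$. Consider the following experiment, which does not involve $G$.

Give each pair, independently, each of the colors $0,\dots,r$ with probability $\gamma$, and otherwise no color. Call the coloring \emph{typical} if any bounded number $j$ of vertices have $(1+o(1))\gamma^jn$ common neighbors in any prescribed colors. For each $i=1,\dots,r$, run an independent absorber $H_i$ in color $i$ with $\mathcal B=\{K_q^\circ\}$, as follows. Its cliques are uniform among those that avoid the pairs used so far. At the end of a step it proposes, with probability $\beta$, a uniformly random $w$-tuple of vertices. Suppose that this tuple is a sun of color $i$ on unused pairs, with center $K$, and that $H_i+K^\circ$ is decomposable. Then the sun is \emph{accepted}: we add $K^\circ$ to $H_i$ and regard $K$ as used. The \emph{record} of the absorber is its sequence of cliques and accepted suns.

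Let $\xi\ge\beta$ tend to $0$ slowly. Call a vertex $x$ \emph{dead} if, for some $i$, the number of suns of color $i$ with root $x$ that would not be accepted exceeds $\xi^2n^{w-1}$ on average over the steps. By Lemma~\ref{lem:abs}, w.h.p.\ the coloring is typical and at most $\xi n$ vertices are dead.

The experiment is invariant under permutations of $[n]$. So for each $h\le g$, the event that the coloring is typical and all dead vertices lie in $V_h$ has probability at least $\frac12(2g)^{-\xi n}=e^{-\kappa}$, where $\kappa=o(n)$. Let $\nu_h$ be the law of the coloring and the records conditioned on this event. Given the coloring, the $r$ records are still independent.

Reveal the colors of the pairs one at a time, and then the entries of the records one at a time. At each stage let $\nu$ and $\mu$ be the conditional laws of the next item with and without the conditioning. By the chain rule, the relative entropies $\mathrm{KL}(\nu\|\mu)$ have expected sum at most $\kappa$. Since $\mathrm{KL}(\nu\|\mu)=\E_\mu[y\log y-y+1]$ with $y=\nu/\mu$, we also have
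\begin{equation}\label{eq:kl}
\nu\{\nu>2\mu\}+\mu\{\nu<\mu/2\}=O(\mathrm{KL}(\nu\|\mu)).
\end{equation}

We now sample, for each $h$, a coloring with the law given by $\nu_h$. We also sample a graph $\Gamma_*\sim G(n,\gamma)$, which we view as one more coloring. We want all of these to avoid each other and $G$. Proceed pair by pair. A coloring is \emph{exceptional} at a pair if its conditional probability of coloring that pair exceeds $2(r+1)\gamma$. In that case we sample its value independently and call the pair exceptional. The other colorings have total conditional probability at most $1/4$ of coloring the pair. So we can arrange that at most one of them does, and only if the pair is not in $G$.

An exceptional stage has relative entropy $\Omega(1)$, so w.h.p.\ there are $o(n)$ exceptional pairs. Any clique of $\cQ$ that we use on an exceptional pair will be declared virtual. Adding an edge to $G$ multiplies the likelihood of the colorings by at most $2$. So each $\cP^i$ is still bounded given the colorings.

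\subsection{Cutting the leave into pieces}\label{sub:cut}

Let $\rho(x)\in\{0,\dots,q-2\}$ be the residue of $\deg_L(x)$, or equivalently of $\deg_G(x)$, modulo $q-1$. By Chebyshev's inequality, w.h.p.\ $\sum_x\rho(x)=(\frac{q-2}2+o(1))n$.

Let $\Lambda$ be a maximal subgraph of $G^0$ with $\deg_\Lambda\le\rho$. The vertices where this inequality is strict span only edges of $\Lambda$ in $G^0$. Since $G^0\sim G(n,\lambda^2/n)$, w.h.p.\ there are $o(n)$ of them. So we can make $L-\Lambda$ into a simple divisible graph $L'$ by adding a virtual graph of bounded degree with $o(n)$ edges. The graph $\Lambda$ will be left uncovered.

\begin{lemma}\label{lem:cut}
W.h.p.\ there are edge-disjoint cliques of $\cQ$ in $\Gamma_*$ whose sum with $L'$ splits into divisible graphs, called \emph{pieces}, of size bounded in terms of $q$. Each vertex lies in $O(\zeta D)$ pieces.
\end{lemma}

\begin{proof}
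A \emph{chord} from $x$ to $y$ is a walk $f_1,\dots,f_{21}$ from $x$ to $y$, together with edge-disjoint cliques $t_i\ni f_i$. Its \emph{positive half} consists of $f_i$ for odd $i$ and of $t_i-f_i$ for even $i$. This graph has the same degrees modulo $q-1$, and the same size modulo $Q$, as the edge $xy$. The remaining edges form the \emph{negative half}.

If $q\ge4$, apply Theorem~\ref{thm:known}(ii) to $L'$. As $\sqrt n\log n=o(\zeta^2D)$, we get $\Delta(A)=O(\zeta^2D)$. Take a chord for each edge of $A$. In the cliques of a decomposition of $A+L'$, replace the edges of $A$ by positive halves. In those of a decomposition of $A$, replace them by negative halves. The resulting graphs are the pieces.

If $q=3$, first add chords along a Hamilton path of $K_n$, so that the graph is connected. Take an Euler tour $x_0,x_1,\dots,x_{3j}=x_0$. For $i=1,\dots,j$ take a chord from $x_{-i}$ to $x_{2i-1}$. These chords cut the tour into $j+1$ pieces. Piece $i$ consists of the tour edges between chords $i-1$ and $i$, the negative half of chord $i-1$ and the positive half of chord $i$. The first piece has two tour edges, the last has one, and the others have three. So all pieces are divisible.

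In both cases each vertex is an end of $O(\zeta^2D)$ chords, and it remains to find them. In a subfamily of $\cQ$ we can find a graph $\Xi\sim G(n,\zeta p)$ inside $\Gamma_*$, together with a clique of $\Gamma_*$ on each of its edges. Mark an edge as used if its clique shares an edge with another of these cliques. W.h.p.\ this marks a fraction $o(1)$ of the edges at each vertex. Also, w.h.p.\ $\Xi$ is nearly regular, and a random walk of length $10$ from any vertex ends at any given vertex with probability $(1+o(1))/n$.

Choose the walks one at a time, uniformly among those with distinct unused edges. Suppose that the used fraction at each vertex is $o(1)$. Counting from the nearer end of the walk shows that all but a fraction $o(1)$ of the walks between the two given vertices are available. So the vertex at distance $i\le10$ from an end has, up to a constant factor, at most the law of a random walk of length $i$ from that end. As $\Xi$ is nearly regular, the conditional probabilities of visiting a given vertex sum to $O(\zeta^2D)$. By Chernoff's bound, w.h.p.\ each vertex is visited $O(\zeta^2D)=o(\zeta D)$ times, and the procedure is completed.
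\end{proof}

Discard the $o(n)$ pieces that contain a virtual edge. Assign each other piece to a random \emph{unit} in $\{1,\dots,k\}$. W.h.p.\ each vertex lies in $O(\zeta D_0)$ pieces of each unit. Since $g$ is large, each piece misses some $V_h$, and we put it in \emph{group} $h$.

\subsection{The absorption process}\label{sub:run}

We treat the groups one after another. For group $h$ we use the $h$-th coloring. We run absorbers $H_1,\dots,H_r$ whose records will have law $\nu_h$, and one further absorber $H_0$ in color $0$. We first describe an \emph{attempt} on a piece $P$. The vertices of $P$ are called \emph{old}, and those created in the attempt are called \emph{new}.

\begin{enumerate}[(1)]
\item Request a bridge over each edge of $P$ from $\cP^j$, where $j$ is the unit of $P$. All bridges are wanted. After removing the centers we hold $P^{\circ\circ}$.
\item Request a bridge over each edge of $P^{\circ\circ}$. After removing the centers we hold $X^\circ$, where $X$ is the union of the new spines. Each edge of $P^{\circ\circ}$ at an old vertex $x$ gives $x$ exactly $q-2$ neighbors in $X$, and the number of these edges is divisible by $q-1$. So we can split $N_X(x)$ into sets of size $q-1$ whose members come from different bridges. Do this by a fixed rule for all old vertices, and list the resulting sets as $Z_1,Z_2,\dots$. They are disjoint and independent in $X$. Since $r$ is large, there are at most $r$ of them.
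\item Request a bridge over each pair inside each $Z_i$, and keep all its edges.
\end{enumerate}

Let $x$ be the old vertex belonging to $Z_i$, and let $K_i$ be the clique on $Z_i\cup\{x\}$. The ears from (2) on the edges between $x$ and $Z_i$, and the centers from (3) on the pairs in $Z_i$, form a sun with center $K_i$ and root $x$. We hold all the edges of $K_i^\circ$.

The remaining edges that we hold form a graph $B=(X')^\circ$. Here $X'$ is obtained from $X$ by deleting the old vertices and adding the spines from (3). We have shown that
\begin{equation}\label{eq:id}
P+(\text{all the bridges})=(\text{the centers from (1) and (2)})+\sum_iK_i^\circ+B .
\end{equation}
So $B$ is divisible. It is sparse by Lemma~\ref{lem:moves}, and all its vertices are new. For $H_0$ we let $\mathcal B$ be the finite set of possible graphs $B$.

In (2) and (3), the wanted bridges are those for which all edges of the $i$-th sun have color $i$, and all other edges of the bridge have color $0$. Each request in (2) and (3) goes to a subfamily of $\cQ$ of density $\Theta(\pi_0)$. There is a separate subfamily for each unit and each position of a request within an attempt. We abandon the attempt if an answer is empty or repeats a vertex. By Lemma~\ref{lem:req}(i), given the past, the new vertices have bounded joint density.

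We now describe one of the $M$ steps. First each absorber receives its $b$ cliques. For $H_0$ they are uniform among the cliques of color $0$ on unused pairs. For $i\ge1$ they are drawn from $\nu_h$, given the coloring and the record of $H_i$.

Next, let $\nu^i$ be the conditional law under $\nu_h$ of the next entry of the record of $H_i$. This entry is a sun or nothing. A sun of color $i$ is \emph{welcome} if $\nu^i$ gives it probability at least $\beta n^{-w}/2$. A vertex is \emph{open} if, for each $i\ge 1$, at most $2\xi n^{w-1}$ suns of color $i$ rooted at it are not welcome. A piece is \emph{open} if all its vertices are open and $H_0$ rejects at most $\xi n^{v(B)}$ copies of each $B\in\mathcal B$.

Take a maximal vertex-disjoint set of open pieces among those not yet absorbed or discarded. Make at most one attempt, choosing each piece in this set with probability $\theta\beta/n$, where $\theta>0$ is a small constant. The attempt \emph{succeeds} if it is completed, its suns are welcome, its edges of color $0$ are unused, and $H_0+B$ is decomposable. In that case we add $B$ to $H_0$ and each $K_i^\circ$ to $H_i$, and the piece is \emph{absorbed}. If an answer in (1) is empty, the piece is discarded. The bridges of an unsuccessful attempt are not used.

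Let $\chi^i(S)$ be the probability, given the past, that this procedure hands the sun $S$ to $H_i$. The root of $S$ lies in at most one of the chosen pieces. So $\chi^i(S)=O(\theta\beta n^{-w})$, and $\chi^i(S)=0$ unless $S$ is welcome. For small $\theta$ we get $\chi^i\le\nu^i$, and $\chi^i$ has total mass $|\chi^i|\le1/2$. If $H_i$ was not handed a sun, we draw its next entry from
\[
(\nu^i-\chi^i)/(1-|\chi^i|).
\]
If this entry is a sun, we call it a \emph{dummy}. We then add its ears to our graph, put its center $K$ into the packing, and add $K^\circ$ to $H_i$.

In this way the next entry of each record has exactly the law $\nu^i$. Consequently every $H_i$ stays simple and decomposable, and no vertex outside $V_h$ is dead.

We still have to find the cliques and the dummies in $\cQ$. Declare virtual any entry for which $\nu>2\mu$, in the notation of \eqref{eq:kl}. The expected number of these is $O(\kappa)$. All other cliques and dummies are drawn with bounded density. So we can obtain them by rejection sampling from sequences of independent uniform cliques and suns, using $O(M)$ terms in expectation. W.h.p.\ $\cQ$ contains such sequences of length $\sqrt{MN}\gg M$. This is immediate for cliques, and it is Lemma~\ref{lem:stream} for suns.

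Finally, we stop making attempts if \eqref{eq:req} is about to fail for one of the families.

\begin{lemma}\label{lem:run}
W.h.p.\ all but $o(n)$ of the pieces without a poor edge are absorbed.
\end{lemma}

\begin{proof}
\emph{Most requests are answered.} Fix a piece and a position in (2) or (3). The request at this position is determined by the tuple of new vertices created before it. Call the tuple \emph{weak} if the corresponding subfamily has fewer than $2J$ wanted bridges.

Since the coloring is typical, the expected number of wanted bridges is $\Omega(\lambda)$. Take $c_1$ small. By Janson's inequality and \eqref{eq:bal}, any fixed number $j$ of disjoint tuples are all weak with probability $n^{-\Omega(j)}$. Taking $j$ large and using Markov's inequality, w.h.p.\ the fraction of weak tuples is $o(1)$ for every piece and position.

Let $\mathcal E$ be the event that this holds, together with the conclusions of Lemmas~\ref{lem:req}(ii) and~\ref{lem:rem}(ii) for all families. On $\mathcal E$, only pieces with a poor edge are discarded. By Doob's inequality, w.h.p.\ the conditional probability of $\mathcal E$ stays $1-o(1)$ throughout.

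While it does, each attempt absorbs or discards its piece with conditional probability $1-o(1)$. Indeed, given the past, the new vertices created before a request in (2) or (3) are independent of the subfamily that receives the request. They have bounded density, so they form a weak tuple with probability $o(1)$. Bounded density also shows that a repeated vertex, a used edge, a sun that is not welcome, or a rejected $B$ occurs with probability $o(1)$.

\emph{We do not stop early.} It follows that w.h.p.\ each piece has $o(\lambda)$ attempts. Also, the pieces of one unit through a given vertex have $O(\zeta D_0)$ attempts in total. By bounded density, w.h.p.\ each vertex is new $O(\zeta D_0)$ times in each unit. This gives the degree bound in \eqref{eq:req}.

The pieces lie in $G$ and in cliques of $\cQ$, and $p\le n^{-\eps}$. So w.h.p.\ any $z\le qQ\lambda$ vertices span $O(z)$ of their edges, each of which is requested $o(\lambda)$ times. For (2) and (3), the conditional probabilities that an attempt in a given unit makes a request inside a given $z$-set sum to $n^{-\Omega(1)}$. So w.h.p.\ every $z$-set receives $O(z)$ such requests. Hence \eqref{eq:req} holds throughout.

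\emph{Most pieces are often open.} By Lemma~\ref{lem:abs}, w.h.p.\ the condition on $H_0$ fails in $o(M)$ steps. A vertex $x\notin V_h$ is not dead. So there are at most $r\xi M$ steps in which, for some $i$, more than $\xi n^{w-1}$ suns of color $i$ rooted at $x$ would not be accepted.

Suppose that $x$ is not open in some other step. Then for some $i$, suns rooted at $x$ contribute at least $\beta\xi/n$ to $\mu\{\nu<\mu/2\}$. By \eqref{eq:kl}, the expected number of vertices for which this happens in at least $\xi M$ steps is $O(\kappa n/(\beta\xi^2M))$. The expected number of pieces through these vertices is
\[
O\Big(\frac{\kappa n\cdot\zeta D}{\beta\xi^2M}\Big)=O(\kappa)=o(n),
\]
since $\xi\ge\beta$, $M\ge\beta nD$ and $\zeta=\beta^4$. Every other piece is open in at least $M/2$ steps.

\emph{Open pieces are processed.} Suppose that such a piece $P$ is never absorbed or discarded. By maximality, in each step where $P$ is open, some piece meeting $P$ is attempted with probability at least $\theta\beta/n$. By Chernoff's bound, w.h.p.\ for every such $P$ there are at least $\theta\beta M/(4n)=\Omega(\zeta^{1/2}D)$ attempts on pieces meeting it. But we have seen that there are only $O(\zeta D)$ of these.
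\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $W$ be the set of nonvirtual cliques of $\cQ$ that we used in chords, successful attempts, dummies and absorbers. Within one color they are edge-disjoint by construction. Away from exceptional pairs, different colors are disjoint from each other and from $G$. So $W$ is a packing that avoids $G$.

We now pack $G(\delta)+\bigcup W$ together with the virtual edges. Take the cliques removed after time $s$, the members of the families $\cP^i$ that were not used in successful attempts, the centers in \eqref{eq:id}, the centers of the dummies, and decompositions of all the final absorbers. Only $\Lambda$ and the unabsorbed pieces are left. Then delete the cliques that contain a virtual edge. W.h.p.\ there are $o(n)$ of them.

Whether a pair is poor is independent of whether it lies in $G$ or in a clique of $\cQ$. If $k>1$, then by \eqref{eq:poor} w.h.p.\ there are no poor pairs. If $k=1$, then $N=n^{2q/(q+1)+o(1)}$, and the expected number of pieces with a poor edge is $O(Nn^{-a+\eps/2})$. So by Lemma~\ref{lem:run}, w.h.p.
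\[
\ell_q\Big(G(\delta)+\bigcup W\Big)\le\Big(\frac{q-2}4+o(1)\Big)n+n^{\frac{2q}{q+1}-a+\eps}.
\]

Let $\mathcal W$ be the collection of all packings $W$ in $K_n-G(\delta)$ that satisfy this inequality. By Lemma~\ref{lem:spr}, w.h.p.\ $\cT$ contains some $W\in\mathcal W$. Since $G=G(\delta)+\bigcup\cT$, adding the cliques of $\cT\setminus W$ gives a packing of $G$ with the same leave. \qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

At $p=p_q$ we have $d=(\frac{q-1}{q+1}+o(1))\log n$. So if $(1+\eps)p_q\le p\le n^{-\eps}$, then Theorem~\ref{thm:main} applies with some $a>\frac{q-1}{q+1}$. After decreasing $\eps$, its second term is $o(n)$. The lower bound $\ell_q(G)\ge\frac12\sum_x\rho(x)$ matches its first term. For $p\ge n^{-1/(2q)}$ we use Theorem~\ref{thm:dkp}. This proves (i).

Now let $d=O(\log n)$, and let $X$ count the edges of $G$ that lie in no copy of $K_q$. By Harris's inequality, $\E X\ge(1-o(1))\binom n2pe^{-d}$. By Janson's inequality and \eqref{eq:bal}, two given edges of $G$ both lie in no copy with probability at most $(1+o(1))e^{-2d}$. So by Chebyshev's inequality, if $n^2pe^{-d}\to\infty$, then w.h.p.
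\[
\ell_q(G)\ge X\ge(1-o(1))\binom n2pe^{-d}.
\]
This gives (ii) and the lower bound in (iii). The upper bound in (iii) follows from Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}

Our argument does not give exact decompositions. Suppose that $d\ge(\frac{2q}{q+1}+\eps)\log n$, so that every edge lies in a copy of $K_q$. One would expect $G(n,p)$ conditioned on being divisible to be decomposable w.h.p. The main obstacle is the conditioning in Section~\ref{sub:cond}, which costs $o(n)$ edges. The proof is also not algorithmic, since Lemma~\ref{lem:abs} shows that decompositions exist without constructing them.

It would be interesting to extend Theorem~\ref{thm:main} to uniform hypergraphs. The entropy argument does not seem to depend on the uniformity. However, the role of dead vertices would be played by sets of two or more vertices, and a random permutation can no longer move all of these out of the way.

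\end{document}
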